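\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{Global weak solutions and continuation after blow-up\\ for the focusing cubic NLS equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing cubic nonlinear Schr\"odinger (NLS) equation in $\R^3$,
\[
i\partial_tu+\Delta u+|u|^2u=0,
\]
which is mass-supercritical. We prove that every $u_0\in L^2$ gives rise to a global weak solution, with no assumption of size or symmetry. On each compact interval of positive times this solution is locally in $H^2$ outside finitely many points. Mass is locally conserved except at these points, where it can only be absorbed. The solution can be chosen arbitrarily close to the free evolution of $u_0$, and for large times it is an $H^2$ solution that scatters. It follows that an $H^1$ solution can be continued as a weak solution beyond its blow-up time if and only if its nonlinear term is locally integrable up to that time. In particular, every radial blow-up solution can be continued for all times.
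\end{abstract}

\section{Introduction}

This paper deals with the initial value problem (IVP) for the focusing cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u+|u|^2u=0,\quad x\in\R^3,\ t>0,\\
u(0)=u_0 .
\end{cases}
\end{equation}
It is the basic model for wave collapse in plasmas, optics and Bose--Einstein condensates; see Sulem and Sulem \cite{SS}.

Function spaces are over $\R^3$ unless otherwise indicated. We write $B_R=\{|x|<R\}$, $H^\infty=\bigcap_kH^k$, $F(u)=|u|^2u$ and $j[u]=\im(\bar u\nabla u)$. Solutions in $H^1$ preserve the mass and the energy
\[
M[u]=\int|u|^2\,dx,\qquad E[u]=\frac12\int|\nabla u|^2\,dx-\frac14\int|u|^4\,dx,
\]
and the first of these laws has the local form $\partial_t|u|^2+2\dv j[u]=0$. The scaling $u(t,x)\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the $\dot H^{1/2}$ and $L^3$ norms, so the equation is mass-supercritical and energy-subcritical.

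For $u_0\in H^1$ there is a unique maximal solution $u\in C([0,T^*);H^1)$; see Cazenave \cite{Caz}. If $E[u_0]<0$, then $T^*<\infty$. This was shown by Glassey \cite{Gl} for finite variance, by Ogawa and Tsutsumi \cite{OT} for radial data, and recently by Yang \cite{Ya} in general. For radial solutions, Merle and Rapha\"el \cite{MR} proved that the critical $L^3$ norm diverges at $T^*$. Two questions then arise. Does \eqref{NLS} have global weak solutions for large data? Can a solution that blows up be continued?

For the mass-critical equation there are several answers. Merle \cite{Me} studied the continuation of the minimal mass blow-up solution, and Fibich and Klein \cite{FK} compared various continuations. In dimensions $d\ge4$, Tao \cite{Tao} obtained global weak solutions for all $L^2$ data, together with a class in which they are unique. His arguments use that the mass controls the nonlinear term in $L^1_{\rm loc}$ and that the local theory can be restarted from $L^2$ data. Neither is true for \eqref{NLS}, and the energy gives no a priori bound either. To our knowledge, global weak solutions of \eqref{NLS} were not known to exist even for general Schwartz data.

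The physics literature suggests what such solutions may look like. According to the formal and numerical studies of Malkin \cite{Ma} and of Kosmatov, Shvets and Zakharov \cite{KSZ}, a collapse can leave behind a persistent point singularity that absorbs mass. We answer the first question in a class of solutions of this kind.

\begin{definition}\label{defweak}
A \emph{weak solution} on an interval $I$ is a weakly continuous map $u:I\to L^2$ such that $u\in L^3(J\times B_R)$ for all compact $J\subset I$ and $R>0$, and
\begin{equation}\label{weak}
\int\big(u(t_2)-u(t_1)\big)\varphi\,dx=i\int_{t_1}^{t_2}\!\!\int\big(u\Delta\varphi+F(u)\varphi\big)\,dx\,dt
\end{equation}
for all $t_1,t_2\in I$ and $\varphi\in C_c^\infty(\R^3)$. If $I$ is compact, we say that $u$ has \emph{finitely many sinks} on $I$ when there is a finite set $\Lambda\subset\R^3$ with the following properties.
\begin{itemize}
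\item[(a)] $u\in C^1(I;L^2)\cap C(I;L^3\cap H^s)\cap C(I;H^2_{\rm loc}(\R^3\setminus\Lambda))$ for every $s<\frac12$.
\item[(b)] For every $t\in I$ we have $j[u(t)]\in L^1$ and, in $\mathcal D'(\R^3)$,
\begin{equation}\label{localmass}
\partial_t|u|^2+2\dv j[u]=-\sum_{a\in\Lambda}m_a(t)\,\delta_a,\qquad m_a(t)\ge0 .
\end{equation}
\end{itemize}
\end{definition}

Thus the nonlinear term is an ordinary function, and the equation holds across the singular points with no source term. By \eqref{localmass}, the mass is non-increasing. Both notions are preserved when we join solutions that agree at a common endpoint. Our main result is the following.

\begin{thm}\label{thm1}
Let $u_0\in L^2(\R^3)$ and $\eps>0$. There exists a weak solution $u\in C([0,\infty);L^2)$ of \eqref{NLS} such that
\begin{itemize}
\item[(i)] $u$ has finitely many sinks on every compact subinterval of $(0,\infty)$;
\item[(ii)] $\|u(t)-e^{it\Delta}u_0\|_{L^2}\le\eps$ for all $t\ge0$;
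\item[(iii)] $u\in C([T,\infty);H^2)$ for some $T>0$, and $e^{-it\Delta}u(t)$ converges in $H^2$ as $t\to\infty$.
\end{itemize}
\end{thm}

By (ii), the total absorbed mass is at most $2\eps\|u_0\|_{L^2}$. Since the data are only required to have finite mass, the theorem can be applied at a blow-up time. This leads to our second result.

\begin{thm}\label{thm2}
Let $u\in C([0,T^*);H^1)$ be a maximal solution of \eqref{NLS} with $T^*<\infty$. Then $u$ extends to a weak solution on $[0,\infty)$ if and only if
\begin{equation}\label{integrable}
\int_0^{T^*}\!\!\int_{B_R}|u|^3\,dx\,dt<\infty\quad\text{for all }R>0 .
\end{equation}
In that case the extension can be chosen to have non-increasing mass, to have finitely many sinks on each compact subinterval of $(T^*,\infty)$, and to scatter. Condition \eqref{integrable} holds whenever $\int_0^{T^*}\|\nabla u(t)\|_{L^2}\,dt<\infty$, and it holds for every radial $u_0\in H^1$.
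\end{thm}

We do not prove \eqref{integrable} for all non-radial solutions. For these, Theorem \ref{thm1} still gives a global weak solution that agrees with $u$ on $[0,T_0]$, for any prescribed $T_0<T^*$.

Both theorems are existence results and do not select a canonical solution. The sinks need not lie at blow-up points, the continuation of a radial solution need not be radial, and we do not claim that it is the limit of a regularized model. Property (ii) also shows that \eqref{localmass} does not force agreement with the $H^1$ solution while the latter exists. In contrast, Luo and Zheng \cite{LZ} proved uniqueness in $C(I;\dot H^{1/2})$, just above the regularity in Definition \ref{defweak}. For non-uniqueness on the circle, with the nonlinear term understood in a generalized sense, see Christ \cite{Ch} and Peng \cite{Pe}.

Let us describe the proof of Theorem \ref{thm1}. The equation $\Delta W+F(W)=0$ has distributional solutions $W_q$ that are singular at the origin and, away from it, close to the potential $q/|x|$ of a small complex charge $q$. We place such solutions, with time dependent charges, at the points of a fine lattice. Together they act on the rest of the wave as a prescribed force $g$. Their sum is not small in $L^3$, but it is small in $L^{3,\infty}$, and this suffices to correct it to an exact solution. The mass flux into each singular point has the right sign when $g$ is strictly dissipative. We choose $g$ to cancel the nonlinear term and to damp the wave far from the origin. The damping makes rough data smooth at positive times, and infinitely many such steps, accumulating at $t=0$, reach any $u_0\in L^2$.

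Several of these ideas come from other problems. The singular steady states go back to Aviles \cite{Av} and to Ni and Sacks \cite{NS}, who used them to prove non-uniqueness for the heat equation. Pacard \cite{Pa} glued many of them in the elliptic setting. The effective term produced by many small singularities is analogous to that of Cioranescu and Murat \cite{CM}. Strict subsolutions were used to construct weak solutions of the Euler equations by De Lellis and Sz\'ekelyhidi \cite{DS} and Wiedemann \cite{Wi}. Here a single contraction argument takes the place of convex integration, which is why the singular set stays finite. Working with one time derivative instead of two space derivatives is a device of Kato \cite{Ka}.

Section \ref{sec2} contains the singular steady states, and Section \ref{sec3} the approximate solution built from them. In Section \ref{sec4} we prove the two propositions on which the construction rests. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec5} and \ref{sec6}.

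\section{A family of singular steady states}\label{sec2}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi_r(x)=\chi(|x|/r)$, $\chi_\infty=1$ and
\[
\eta(x)=\frac{\chi''(|x|)}{4\pi|x|},\qquad \eta_r(x)=r^{-3}\eta(x/r).
\]
Then $\eta\in C_c^\infty$ and $\int\eta\,dx=\int_0^\infty s\chi''(s)\,ds=1$. We denote by $D_q$ the real derivative with respect to $q\in\mathbb C$.

\begin{lemma}\label{lemW}
There are radial functions $W_q$ on $B_1\setminus\{0\}$, defined for $|q|\le\frac14$ and smooth in $(q,x)$, with the following properties. All constants are absolute.
\begin{itemize}
\item[(i)] $W_{\omega q}=\omega W_q$ if $|\omega|=1$, and $W_q\ge0$ if $q\ge0$. The map $q\mapsto W_q$ is continuous into $L^3(B_1)$, and
\[
\int_{B_1}|W_q|^3\,dx=4\pi|q|,\qquad \Delta W_q+F(W_q)=0\quad\text{in }\mathcal D'(B_1).
\]
\item[(ii)] With $\tau=\log(1/|x|)$,
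\[
|W_q|\le\frac{|q|}{|x|},\quad|\nabla W_q|\le\frac{|q|}{|x|^2},\quad|D_qW_q|\le\frac C{|x|},\quad|D_q^2W_q|\le\frac{C(1+\tau)^2}{|x|}.
\]
\item[(iii)] For $0<r\le\frac14$, let $K_r(q,\cdot)=W_q\Delta\chi_r+2\nabla W_q\cdot\nabla\chi_r$. Then $K_r=4\pi q\,\eta_r+\widetilde K_r$, where $\widetilde K_r$ is supported in $\{r\le|x|\le2r\}$ and
\[
|\widetilde K_r|\le C|q|^3r^{-3}\log(1/r),\qquad|D_q\widetilde K_r|\le C|q|^2r^{-3}\log(1/r).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $0\le\lambda\le\frac1{16}$, let $y=y(\tau,\lambda)$ solve
\begin{equation}\label{ode}
y''+y'+\lambda y^3=0,\qquad y(0)=1,\quad y'(0)=0 .
\end{equation}
If $\lambda=0$, then $y=1$. If $\lambda>0$, we claim that
\begin{equation}\label{trap}
0<y<1,\qquad-2\lambda y^3<y'<0\qquad\text{for all }\tau>0 .
\end{equation}
This is true for small $\tau$. At a first time of failure we still have $0<y<1$, because $-2\lambda y\le y'<0$ before that time. If $y'=0$ there, then $y''<0$. If $y'+2\lambda y^3=0$ there, then $(y'+2\lambda y^3)'=\lambda y^3(1-12\lambda y^2)>0$. Both are impossible at a first time of failure, so \eqref{trap} holds.

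In particular $0\le y+y'\le1$. Integrating \eqref{ode} gives $y+y'+\lambda\int_0^\tau y^3=1$. Since $y$ decreases, it follows for $\lambda>0$ that
\begin{equation}\label{ylimit}
y,\,y'\to0\ \text{ as }\tau\to\infty,\qquad\lambda\int_0^\infty y^3\,d\tau=1 .
\end{equation}

Next, suppose that $Z''+Z'+3\lambda y^2Z=H$ and $Z(0)=Z'(0)=0$. With $P=Z'+\frac12Z$ we have
\[
Z'=-\tfrac12Z+P,\qquad P'=-\tfrac12P+(\tfrac14-3\lambda y^2)Z+H .
\]
As $0\le3\lambda y^2\le\frac14$, this gives $(|P|+\frac12|Z|)'\le|H|$ almost everywhere. Hence $|Z|+|Z'|\le C\int_0^\tau|H|$. We apply this to $y_1=\partial_\lambda y$, for which $H=-y^3$, and then to $y_2=\partial_\lambda^2y$, for which $H=-6y^2y_1-6\lambda yy_1^2$. Together with \eqref{trap} and \eqref{ylimit}, we obtain
\begin{equation}\label{yder}
|y-1|+|y'|\le2\lambda(1+\tau),\qquad|y_1|+|y_1'|\le C\min\{\tau,\lambda^{-1}\},\qquad|y_2|\le C\tau^2 .
\end{equation}

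Now put $\psi(q,\tau)=q\,y(\tau,|q|^2)$ and $W_q(x)=|x|^{-1}\psi(q,\log(1/|x|))$. For $x\ne0$,
\[
\partial_{|x|}W_q=-|x|^{-2}(\psi+\psi_\tau),\qquad\Delta W_q=|x|^{-3}(\psi_{\tau\tau}+\psi_\tau)=-F(W_q).
\]
The value of the $L^3$ norm follows from \eqref{ylimit}. Also $|x|^2(|W_q|+|\nabla W_q|)\to0$ as $x\to0$, so by Green's formula the equation holds across the origin. Pointwise convergence together with convergence of the norms gives continuity in $L^3$. This proves (i).

Item (ii) follows from \eqref{trap} and \eqref{yder}. For the bound on $D_qW_q$ we use $|q|^2|y_1|\le C$. Finally,
\[
K_r(q,x)=\frac{\chi''(|x|/r)}{r^2|x|}\,\psi-\frac{2\chi'(|x|/r)}{r|x|^2}\,\psi_\tau ,
\]
and \eqref{yder} gives $|D_q^k(\psi-q)|+|D_q^k\psi_\tau|\le C|q|^{3-k}(1+\tau)$ for $k=0,1$. This proves (iii).
\end{proof}

\section{Subsolutions and an approximate solution}\label{sec3}

\begin{definition}
Let $I=[0,T]$. A function $v\in C^\infty(I;H^\infty)$ is a \emph{strict subsolution} if its \emph{force}
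\[
g=i\partial_tv+\Delta v+F(v)
\]
belongs to $C_c^\infty((0,T)\times\R^3)$ and, for some $\kappa>0$,
\begin{equation}\label{strict}
\im(\bar vg)\le-\kappa|g| .
\end{equation}
\end{definition}

Fix a strict subsolution $v$. Choose $R$ with $\operatorname{supp}g\subset I\times B_R$ and put $\Omega=B_{R+1}$. Let $h>0$ be small and $\sigma=h^{1/2}$. Whenever $h$ is present, the constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $v$, but not on $h$ or $t$. For $a\in h\Z^3$ define
\begin{equation}\label{charges}
q_a(t)=-\frac{h^3}{4\pi}\,g(t,a),\qquad V_a(t,x)=W_{q_a(t)}(x-a).
\end{equation}
These vanish unless $a$ lies in the finite set $\Lambda=h\Z^3\cap B_R$. The approximate solution $U$ and its error $\mathcal E$ are
\[
w=\sum_{a\in\Lambda}\chi_\sigma(x-a)V_a,\qquad U=v+w,\qquad\mathcal E=i\partial_tU+\Delta U+F(U),
\]
where $\Delta U$ is taken in $\mathcal D'(\R^3)$.

Let $Q_a$ be the cube of side $h$ centered at $a\in h\Z^3$, and set $b(x)=h^3|x-a|^{-1}\mathbf 1_\Omega(x)$ for $x\in Q_a$. Since $|\{b>\mu\}|\lesssim h^{-3}(h^3/\mu)^3$ and $\Omega$ is bounded, we have the Lorentz space bounds
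\begin{equation}\label{bnorm}
\|b\|_{L^{3,\infty}}+\|b\|_{L^2}\lesssim h^2,\qquad\|b^2\|_{L^{6/5,2}}\lesssim h^4 .
\end{equation}

\begin{lemma}\label{lemU}
The following statements hold for small $h$.
\begin{itemize}
\item[(i)] On $Q_a$ we have $w=V_a+\widetilde w_a$, where $\widetilde w_a$ is smooth and
\[
|V_a|+|\partial_tV_a|\lesssim b,\qquad|\widetilde w_a|+|\partial_t\widetilde w_a|\lesssim h\mathbf 1_\Omega .
\]
\item[(ii)] $w\in C^1(I;L^2)\cap C(I;L^3\cap H^s)$ for every $s<\frac12$.
\item[(iii)] $\mathcal E$ is a function, and $|\mathcal E|+|\partial_t\mathcal E|\lesssim b^2+k$ with $\sup_t\|k(t)\|_{L^2}\lesssim h^{1/2}$.
\end{itemize}
Moreover, $w$ and $\mathcal E$ are smooth on $I\times(\R^3\setminus\Lambda)$ and vanish for $t$ near $0$ and near $T$.
\end{lemma}

\begin{proof}
(i) If $x\in Q_a$, then $\chi_\sigma(x-a)=1$, and $|x-a'|\ge c|a-a'|$ for every other lattice point $a'$. Summing over those $a'\ne a$ with $|x-a'|\le2\sigma$, we get
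\begin{equation}\label{sums}
\sum_{a'}\frac{h^3}{|x-a'|}\lesssim\sigma^2=h,\qquad\sum_{a'}\frac{h^9}{|x-a'|^3}\lesssim h^5 .
\end{equation}
The charges and their time derivatives are $O(h^3)$, so (i) follows from Lemma \ref{lemW}(ii).

(ii) The same lemma gives
\[
|\partial_t^2V_a|\lesssim\frac{h^3}{|x-a|}+\frac{h^6(1+|\log|x-a||)^2}{|x-a|}.
\]
We sum the first terms by \eqref{sums}, and the $O(h^{-3})$ second terms by the triangle inequality in $L^2$. With (i) and \eqref{bnorm}, this yields
\begin{equation}\label{wL2}
\|w\|_{L^2}+\|\partial_tw\|_{L^2}+\|\partial_t^2w\|_{L^2}\lesssim h .
\end{equation}
Thus $w\in C^1(I;L^2)$, and $w\in C(I;L^3)$ by Lemma \ref{lemW}(i). Also $w(t)$ is bounded in $W^{1,r}$ for every $r<\frac32$, hence in $H^s$ for every $s<\frac12$. Continuity in $H^s$ follows by interpolation.

(iii) By Lemma \ref{lemW}(i), $\Delta(\chi_\sigma W_q)=K_\sigma(q,\cdot)-\chi_\sigma F(W_q)$ in $\mathcal D'(\R^3)$. Therefore $\mathcal E=i\partial_tw+\mathcal E_1+\mathcal E_2$, where
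\[
\mathcal E_1=g+\sum_aK_\sigma(q_a,x-a),\qquad\mathcal E_2=F(v+w)-F(v)-\sum_a\chi_\sigma(x-a)F(V_a).
\]
The term $i\partial_tw$ is controlled by \eqref{wL2}. By Lemma \ref{lemW}(iii) and \eqref{charges},
\[
\mathcal E_1=g-\sum_ah^3g(t,a)\,\eta_\sigma(x-a)+\sum_a\widetilde K_\sigma(q_a,x-a).
\]
The first sum is a Riemann sum for $\eta_\sigma*g$, with error $O(h/\sigma)$, and $\eta_\sigma*g-g=O(\sigma)$. The second sum has $O(\sigma^3h^{-3})$ nonzero terms at each point, so it is $O(h^6\log(1/h))$. The same bounds hold after one time derivative. Hence $|\mathcal E_1|+|\partial_t\mathcal E_1|\lesssim h^{1/2}\mathbf 1_\Omega$.

On $Q_a$, with $\widetilde v=v+\widetilde w_a$, we write
\[
\mathcal E_2=\big[F(V_a+\widetilde v)-F(V_a)-F(\widetilde v)\big]+\big[F(\widetilde v)-F(v)\big]-\sum_{a'\ne a}\chi_\sigma(x-a')F(V_{a'}).
\]
The first bracket contains only terms of degree one or two in $V_a$. So (i) and \eqref{sums} give $|\mathcal E_2|+|\partial_t\mathcal E_2|\lesssim b^2+b+h\mathbf 1_\Omega$, and (iii) follows. The last assertion is clear from the definitions.
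\end{proof}

\section{The two main propositions}\label{sec4}

The first proposition says that a strict subsolution is close to true solutions with finitely many sinks. It will be important that the initial value may vary in a small ball.

\begin{prop}\label{prop1}
Let $v$ be a strict subsolution on $I=[0,T]$ with force $g$, and let $\eps>0$. There is $\delta>0$ such that to each $\phi\in H^2$ with $\|\phi-v(0)\|_{H^2}\le\delta$ one can assign a weak solution $u_\phi$ with finitely many sinks on $I$ and $u_\phi(0)=\phi$. The map $\phi\mapsto u_\phi(T)$ is continuous from $H^2$ to $H^2$, and
\begin{gather}
\sup_{t\in I}\|u_\phi(t)-v(t)\|_{L^2}+\|u_\phi(T)-v(T)\|_{H^2}\le\eps,\label{p1a}\\
\int_I\int_{B_\rho}|u_\phi|^3\le16\int_I\int_{B_{\rho+1}}\big(|v|^3+|g|\big)+\eps\qquad\text{for all }\rho>0.\label{p1b}
\end{gather}
\end{prop}

The second provides subsolutions that follow a free wave and, at the end, remove its part far from the origin.

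\begin{prop}\label{prop2}
Let $v_0\in C_c^\infty$, $T>0$, $\eps>0$ and $0<\rho\le\infty$. There is a strict subsolution $v$ on $I=[0,T]$ with $v(0)=v_0$ and force $g$ such that
\begin{gather}
\|v(T)-\chi_\rho e^{iT\Delta}v_0\|_{H^2}\le\eps,\label{p2a}\\
\sup_{t\in I}\|v(t)-e^{it\Delta}v_0\|_{L^2}\le\|(1-\chi_\rho)e^{iT\Delta}v_0\|_{L^2}+\eps,\label{p2b}\\
\int_I\int_{B_\rho}\big(|v|^3+|g|\big)\le C_0T^{1/4}\|v_0\|_{L^2}^3+\eps,\label{p2c}
\end{gather}
where $C_0$ is an absolute constant.
\end{prop}

Both proofs are given in Subsection \ref{sub42}, after three lemmas.

\subsection{Preliminary lemmas}

For an interval $J$ let
\[
S(J)=C(J;L^2)\cap L^2(J;L^{6,2}),\qquad N(J)=L^1(J;L^2)+L^2(J;L^{6/5,2}).
\]
We use the endpoint Strichartz estimate of Keel and Tao \cite[Theorem 10.1]{KT} in its Lorentz form. It states that, for $J=[0,t_1]$ and an absolute constant $C_S$,
\begin{equation}\label{str}
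\Big\|e^{it\Delta}z_0+i\int_0^te^{i(t-t')\Delta}f(t')\,dt'\Big\|_{S(J)}\le C_S\big(\|z_0\|_{L^2}+\|f\|_{N(J)}\big).
\end{equation}
From O'Neil \cite{ON} we use the embeddings $H^1\subset L^{6,2}$ and $L^{6/5,2}\subset H^{-1}$, and the H\"older inequality
\begin{equation}\label{holder}
\|f_1f_2f_3\|_{L^{6/5,2}}\le C\|f_1\|_{L^{3,\infty}}\|f_2\|_{L^{3,\infty}}\|f_3\|_{L^{6,2}} .
\end{equation}
In the next two lemmas we keep the notation of Section \ref{sec3}. We first correct $U$ to an exact solution.

\begin{lemma}\label{lemz}
Let $h$ be small and $\|z_0\|_{H^2}\le h^{1/2}$. There exists $z\in C^1(I;L^2)\cap C(I;H^1)$ with $z(0)=z_0$ such that $u=U+z$ satisfies $i\partial_tu+\Delta u+F(u)=0$ in $\mathcal D'(\R^3)$ for each $t\in I$. Moreover,
\begin{itemize}
\item[(i)] $\|z(t)\|_{H^1}+\|\partial_tz(t)\|_{L^2}\lesssim h^{1/2}$;
\item[(ii)] $z(t)=z^{(1)}+z^{(2)}$ with $\|z^{(1)}\|_{L^\infty}\lesssim h^{1/2}$ and $\|z^{(2)}\|_{L^6}\lesssim h^4$;
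\item[(iii)] $z\in C(I;H^2_{\rm loc}(\R^3\setminus\Lambda))$, $\|z(T)\|_{H^2}\lesssim h^{1/2}$, and $z_0\mapsto z(T)$ is continuous in $H^2$.
\end{itemize}
\end{lemma}

\begin{proof}
With $G(z)=F(U+z)-F(U)$, the equation to be solved is
\begin{equation}\label{zeq}
i\partial_tz+\Delta z+G(z)+\mathcal E=0,\qquad z(0)=z_0 .
\end{equation}

\textbf{Step 1.} Split $I$ into $L$ consecutive intervals $J_1,\dots,J_L$ of equal length. Let $X$ be the space of functions with $z,\partial_tz\in S(I)$, and $Y$ the space of functions with $f,\partial_tf\in N(I)$. We give them the norms
\[
\|z\|_X=\sum_{n=1}^L2^{-n}\big(\|z\|_{S(J_n)}+\|\partial_tz\|_{S(J_n)}\big),\qquad
\|f\|_Y=\sum_{n=1}^L2^{-n}\big(\|f\|_{N(J_n)}+\|\partial_tf\|_{N(J_n)}\big).
\]
Let $G_1(z)$ be the part of $G(z)$ that is linear in $(z,\bar z)$. By Lemma \ref{lemU}(i), $|U|+|\partial_tU|\lesssim1+b$, so
\[
|G_1(z)|+|\partial_tG_1(z)|\lesssim(1+b^2)(|z|+|\partial_tz|).
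\]
By \eqref{holder} and \eqref{bnorm}, $\|G_1(z)\|_Y\le C(T/L+h^4)\|z\|_X$ with $C$ independent of $L$ and $h$. We fix $L$, depending only on $v$, so that this is at most $(8C_S)^{-1}\|z\|_X$ for all small $h$.

Since $z,\partial_tz\in L^2(I;L^{6,2})$, the space $X$ embeds in $C(I;L^2\cap L^{6,2})\subset C(I;L^3)$. Also $U$ and $\partial_tU$ are bounded in $L^\infty(I;L^{3,\infty})$, uniformly in $h$. Each remaining term of $G(z)$ or $\partial_tG(z)$ is a product of three factors, at least two of which involve $z$, and at most one of which is differentiated. We apply \eqref{holder}, placing $\partial_tz$ in $L^2(I;L^{6,2})$ if it is present, and one factor $z$ otherwise. Differences are treated in the same way. For $\|z\|_X,\|z'\|_X\le r\le1$ we obtain
\begin{equation}\label{lip}
\|G(z)-G(z')\|_Y\le\big((8C_S)^{-1}+Cr\big)\|z-z'\|_X .
\end{equation}
Finally, $\|\mathcal E\|_Y\lesssim h^{1/2}$ by Lemma \ref{lemU}(iii) and \eqref{bnorm}.

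\textbf{Step 2.} For $z\in X$ with $z(0)=z_0$, define
\[
\Psi(z)=e^{it\Delta}z_0+i\int_0^te^{i(t-t')\Delta}\big(G(z)+\mathcal E\big)(t')\,dt' .
\]
We have $G(z)+\mathcal E\in W^{1,1}(I;H^{-1})$, and $w=\mathcal E=0$ at $t=0$. Hence
\[
\partial_t\Psi(z)=e^{it\Delta}z_1+i\int_0^te^{i(t-t')\Delta}\,\partial_t\big(G(z)+\mathcal E\big)(t')\,dt',
\]
where $z_1=i\big(\Delta z_0+F(v(0)+z_0)-F(v(0))\big)$. The map $z_0\mapsto z_1$ is Lipschitz from the unit ball of $H^2$ to $L^2$ and vanishes at $0$. On $J_n$ the Duhamel integrals involve only $J_1,\dots,J_n$, and $\sum_{n\ge m}2^{-n}\le2\cdot2^{-m}$. So \eqref{str} gives
\[
\|\Psi(z)\|_X\le C\|z_0\|_{H^2}+2C_S\|G(z)+\mathcal E\|_Y,
\]
and likewise for differences. By \eqref{lip}, for a suitable constant $C_1$ and all small $h$, the map $\Psi$ is a contraction of the closed set
\[
\{z\in X:\ z(0)=z_0,\ \|z\|_X\le C_1h^{1/2}\},
\]
which contains $e^{it\Delta}z_0$. Its fixed point $z$ solves \eqref{zeq}, and $z_0\mapsto z$ is Lipschitz from $H^2$ to $X$.

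\textbf{Step 3.} At each time, \eqref{zeq} reads
\begin{equation}\label{ell}
(1-\Delta)z=z+i\partial_tz+G(z)+\mathcal E .
\end{equation}
The right-hand side lies in $C(I;H^{-1})$, so $z\in C(I;H^1)$. Since $|G(z)|\lesssim(1+b^2)|z|+|z|^3$, it can be written as $f_1+f_2$ with $\|f_1\|_{L^2}\lesssim h^{1/2}$ and $|f_2|\lesssim b^2(1+|z|)$. By \eqref{bnorm} and \eqref{holder}, $\|f_2\|_{H^{-1}}\lesssim h^4$. Thus $z^{(1)}=(1-\Delta)^{-1}f_1$ is $O(h^{1/2})$ in $H^2$, and $z^{(2)}=(1-\Delta)^{-1}f_2$ is $O(h^4)$ in $H^1$. This proves (i) and (ii).

Away from $\Lambda$, the functions $U$ and $\mathcal E$ are smooth, and $z\in C(I;L^6)$. So the right-hand side of \eqref{ell} lies in $C(I;L^2_{\rm loc}(\R^3\setminus\Lambda))$, and interior elliptic regularity applies. At $t=T$ we have $U=v$ and $\mathcal E=0$. The right-hand side is then $O(h^{1/2})$ in $L^2$ and depends continuously on $z\in X$. This proves (iii).
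\end{proof}

We now compute the flux of mass into the singular points. The charges pass through zero as they are switched on and off, so every error term must be proportional to $|q_a(t)|$.

\begin{lemma}\label{lemflux}
For small $h$, the solution $u$ of Lemma \ref{lemz} satisfies property (b) of Definition \ref{defweak}.
\end{lemma}

\begin{proof}
Fix $t\in I$.

\textbf{Step 1.} We have $v+z\in H^1$, $w\in L^2$ and $\nabla w\in L^{6/5}$. Near $a\in\Lambda$, the function $w-V_a$ is smooth and $j[V_a]=0$, because $V_a$ has constant phase. Therefore $j=j[u]\in L^1$.

The distribution $D=2\re(\bar u\partial_tu)+2\dv j$ vanishes outside $\Lambda$, where $u$ is locally in $H^2$. For a test function $\varphi$, the function $(\varphi-\varphi(a))\chi_r(\cdot-a)$ and its gradient stay bounded as $r\to0$, while its support shrinks to $a$. Its pairing with $D$ thus tends to zero. Consequently
\begin{equation}\label{ma}
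D=-\sum_{a\in\Lambda}m_a\delta_a,\qquad m_a=\lim_{r\to0}2\int\nabla\chi_r(x-a)\cdot j\,dx .
\end{equation}

\textbf{Step 2.} Fix $a\in\Lambda$ and translate it to the origin. Write $q=q_a(t)=\omega|q|$ with $|\omega|=1$, and let $B=B_{h/2}$. On $B$,
\[
\bar\omega u=W+f,\qquad W=W_{|q|}\ge0,\qquad f=\bar\omega(v+\widetilde w_a+z)\in H^1(B).
\]
With $p=\im f$ we have $j=j_0+j[f]$, where $j_0=W\nabla p-p\nabla W$. The term $j[f]$ lies in $L^{3/2}(B)$ and $\|\nabla\chi_r\|_{L^3}$ is independent of $r$, so $j[f]$ does not contribute to the limit \eqref{ma}.

On $B\setminus\{0\}$, the imaginary part of the equation for $\bar\omega u$ is $\re(\bar\omega\partial_tu)+\Delta p+|u|^2p=0$. Since $\Delta W=-W^3$, we get there
\[
\dv j_0=W(\Delta p+W^2p)=-W\re(\bar\omega\partial_tu)-W(|u|^2-W^2)p .
\]
Now $W\le|q|/|x|$ and $\big||u|^2-W^2\big|\le2W|f|+|f|^2$. The function $v+\widetilde w_a$ is bounded, and Hardy's inequality applies to $z$. Using \eqref{wL2}, Lemma \ref{lemz}(i) and $|q|\lesssim h^3$, we find
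\[
\int_{B\setminus\{0\}}|\dv j_0|\le\|W\|_{L^2(B)}\big(\|\partial_tu\|_{L^2}+\|f\|_{L^6(B)}^3\big)+2|q|^2\int_B\frac{|f|^2}{|x|^2}\lesssim|q|\,h^{1/2}.
\]
We test $\dv j_0$ against $\chi_{h/4}-\chi_r$, let $r\to0$, and integrate by parts. This gives
\begin{equation}\label{mflux}
\frac{m_a}2=\int\nabla\chi_{h/4}\cdot j_0\,dx+O(|q|h^{1/2})=-\int p\,K_{h/4}(|q|,x)\,dx+O(|q|h^{1/2}).
\end{equation}

\textbf{Step 3.} By Lemma \ref{lemW}(iii), the kernel in \eqref{mflux} is $O(|q|h^{-3})$, vanishes outside $B$, and has integral $4\pi|q|+O(|q|h)$. By Lemmas \ref{lemU}(i) and \ref{lemz}(ii),
\[
h^{-3}\int_B|f-\bar\omega v(t,a)|\,dx\lesssim h+h^{1/2}+h^{-1/2}h^4\lesssim h^{1/2}.
\]
Hence $m_a=-8\pi\im(\bar q\,v(t,a))+O(|q|h^{1/2})$. By \eqref{charges} and \eqref{strict},
\[
-8\pi\im(\bar q\,v(t,a))=-2h^3\im(\bar vg)(t,a)\ge2\kappa h^3|g(t,a)|=8\pi\kappa|q| .
\]
So $m_a\ge(8\pi\kappa-Ch^{1/2})|q|\ge0$ for small $h$, uniformly in $a$, $t$ and $z_0$.
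\end{proof}

The last lemma produces strict subsolutions from solutions of a damped linear equation.

\begin{lemma}\label{lemsub}
Let $0\le\gamma\in C_c^\infty((0,T)\times\R^3)$ and $v_0\in H^\infty$. Let $v_*$ solve
\begin{equation}\label{damped}
i\partial_tv_*+\Delta v_*+i\gamma v_*=0,\qquad v_*(0)=v_0 .
\end{equation}
For every $\eps>0$ there is a strict subsolution $v$ on $I=[0,T]$ with $v(0)=v_0$ and $\|v-v_*\|_{C(I;H^2)}\le\eps$, whose force satisfies $|g|\le2|v|^3+\gamma|v|$.
\end{lemma}

\begin{proof}
For $0<\nu\le1$ let $\beta(v)=1-\chi(|v|/\nu)$. Given a smooth function $\theta:I\to[0,1]$, consider
\begin{equation}\label{veq}
i\partial_tv+\Delta v+F(v)=\theta(t)\beta(v)\big((1-i\nu)|v|^2-i\gamma\big)v,\qquad v(0)=v_0 .
\end{equation}
The nonlinear terms are smooth, vanish at $v=0$, and are Lipschitz on bounded subsets of $H^2$. So \eqref{veq} has a unique local solution. It is smooth in time with values in $H^\infty$, and it exists as long as its $H^2$ norm stays bounded.

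\textbf{Step 1.} Take $\theta=1$. We show that $v\to v_*$ in $C(I;H^2)$ as $\nu\to0$. Let $\xi=v-v_*$, and work on an interval $[0,T']$ on which $\|\xi\|_{H^2}\le1$. The constants in this step do not depend on $\nu$ or $T'$. We have
\begin{equation}\label{xieq}
i\partial_t\xi+\Delta\xi+i\gamma\xi=\mathcal R(t,x,v),\qquad\mathcal R=-(1-\beta+i\nu\beta)F(v)+i\gamma(1-\beta)v .
\end{equation}
For bounded $v$, the function $\mathcal R$ and its partial derivatives satisfy
\[
|\mathcal R|\lesssim\nu(|v|+\gamma),\qquad|\partial_t\mathcal R|\lesssim\nu|\partial_t\gamma|,\qquad|D_v\mathcal R|\lesssim\nu+\mathbf 1_{\{|v|\le2\nu\}} .
\]
The $L^2$ estimate for \eqref{xieq} gives $\|\xi(t)\|_{L^2}\lesssim\nu$, and the equation gives $\|\partial_t\xi(0)\|_{L^2}\lesssim\nu$. Differentiating \eqref{xieq} in time and using Gronwall's inequality, we get
\[
\sup_{[0,T']}\|\partial_t\xi\|_{L^2}\lesssim\nu+\int_0^{T'}\|\mathbf 1_{\{|v|\le2\nu\}}\partial_tv_*\|_{L^2}\,dt .
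\]
At each time, $\{|v|\le2\nu\}\subset\{|v_*|\le3\nu^{1/2}\}\cup\{|\xi|\ge\nu^{1/2}\}$, and the last set has measure $O(\nu)$. Since $\partial_tv_*$ is bounded,
\[
\sup_{[0,T']}\|\partial_t\xi\|_{L^2}\lesssim\nu^{1/2}+\big\|\mathbf 1_{\{|v_*|\le3\nu^{1/2}\}}\partial_tv_*\big\|_{L^2(I\times\R^3)} .
\]
The right-hand side tends to zero by dominated convergence, because $\partial_tv_*=0$ almost everywhere on $\{v_*=0\}$. By \eqref{xieq}, $\sup_{[0,T']}\|\xi\|_{H^2}\to0$, uniformly in $T'$. A continuity argument now allows $T'=T$ for small $\nu$.

\textbf{Step 2.} Fix $\nu$ so that the solution of Step 1 is within $\eps/2$ of $v_*$ in $C(I;H^2)$. Take $\theta\in C_c^\infty(0,T)$ with $\|1-\theta\|_{L^1(I)}$ small. By Gronwall's inequality in $H^2$, the solution $v$ of \eqref{veq} exists on $I$ and is within $\eps$ of $v_*$.

Its force $g$ is the right-hand side of \eqref{veq}. It has compact support, since $v(t,x)\to0$ uniformly in $t$ as $|x|\to\infty$. Moreover,
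\[
|g|\le\theta\beta\,(2|v|^2+\gamma)|v|,\qquad\im(\bar vg)=-\theta\beta\,(\nu|v|^2+\gamma)|v|^2 .
\]
As $|v|\ge\nu$ wherever $\beta\ne0$, condition \eqref{strict} holds with $\kappa=\nu^2/2$.
\end{proof}

\subsection{Proofs of Propositions \ref{prop1} and \ref{prop2}}\label{sub42}

\begin{proof}[Proof of Proposition \ref{prop1}]
Take $h$ small and $\delta=h^{1/2}$. Let $u_\phi=U+z$ be given by Lemma \ref{lemz} with $z_0=\phi-v(0)$. By Lemmas \ref{lemU}, \ref{lemz} and \ref{lemflux}, it is a weak solution with finitely many sinks. Since $w(T)=0$, the continuity of $\phi\mapsto u_\phi(T)$ and the bound \eqref{p1a} follow from Lemma \ref{lemz} and \eqref{wL2}.

On $Q_a$ we have $|u_\phi|^3\le16(|v|^3+|V_a|^3+|\widetilde w_a|^3+|z|^3)$. For $a\in\Lambda$, Lemma \ref{lemW}(i) gives
\[
\int_{Q_a}|V_a|^3\,dx\le4\pi|q_a|=h^3|g(t,a)|\le\int_{Q_a}|g|\,dx+Ch^4 .
\]
Summing over the cubes that meet $B_\rho$ and integrating in time, we obtain \eqref{p1b} with an error $O(h)$ that does not depend on $\rho$.
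\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $\ell(t)=e^{it\Delta}v_0$. For $0<\mu<1$ define $\Gamma$ by
\[
e^{-\Gamma}=1-(1-\mu)(1-\chi_\rho)\chi_{1/\mu} .
\]
Then $0\le\Gamma\in C_c^\infty$, $\Gamma=0$ on $B_\rho$ and $\chi_\rho\le e^{-\Gamma}\le1$. We fix $\mu$ so small that $\|(e^{-\Gamma}-\chi_\rho)\ell(T)\|_{H^2}\le\eps/2$.

For small $\alpha>0$, let $\vartheta$ be a smooth non-decreasing function on $I$, equal to $0$ on $[0,T-\alpha]$ and to $1$ near $T$. Put $\gamma=\vartheta'(t)\Gamma(x)$ and $\widetilde\ell=e^{-\vartheta\Gamma}\ell$. Then
\[
i\partial_t\widetilde\ell+\Delta\widetilde\ell+i\gamma\widetilde\ell=[\Delta,e^{-\vartheta\Gamma}]\ell .
\]
The right-hand side vanishes for $t\le T-\alpha$ and is bounded in $H^2$ uniformly in $\alpha$. Also $\int_I\|\gamma\|_{W^{2,\infty}}\,dt=\|\Gamma\|_{W^{2,\infty}}$ does not depend on $\alpha$. By Gronwall's inequality, the solution $v_*$ of \eqref{damped} satisfies $\|v_*-\widetilde\ell\|_{C(I;H^2)}=O(\alpha)$. Lemma \ref{lemsub} then gives a strict subsolution $v$ with $v(0)=v_0$ and
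\[
\|v-\widetilde\ell\|_{C(I;H^2)}=O(\alpha),\qquad|g|\le2|v|^3\ \text{ on }I\times B_\rho .
\]

For small $\alpha$ this proves \eqref{p2a}. We have $\widetilde\ell=\ell$ for $t\le T-\alpha$, and $|\widetilde\ell-\ell|\le(1-\chi_\rho)|\ell|$ at later times, which gives \eqref{p2b}. Finally, $|\widetilde\ell|\le|\ell|$, and the Strichartz estimate for the admissible pair $(4,3)$ yields
\[
\int_I\int|\ell|^3\le T^{1/4}\|\ell\|_{L^4(I;L^3)}^3\le CT^{1/4}\|v_0\|_{L^2}^3 .
\]
This gives \eqref{p2c}.
\end{proof}

\section{Global weak solutions for data of finite mass}\label{sec5}

We now apply the two propositions on a sequence of time intervals that accumulate at $t=0$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\ell(t)=e^{it\Delta}u_0$ and $\eps_n=2^{-n}\eps$. It is enough to prove (ii) with $4\eps$ in place of $\eps$.

\textbf{Step 1.} We construct smooth reference states. For $n\ge1$, let $t_n=2^{-n}$ and choose a finite $\rho_n\ge n+1$ such that $\|(1-\chi_{\rho_n})\ell(t_n)\|_{L^2}\le\eps_n$. The operators
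\[
A_n=\chi_{\rho_n}e^{i(t_n-t_{n+1})\Delta}
\]
have norm at most one on $L^2$, and $\|A_n\ell(t_{n+1})-\ell(t_n)\|_{L^2}\le\eps_n$. Hence the limits $\phi_n=\lim_{k\to\infty}A_nA_{n+1}\cdots A_k\ell(t_{k+1})$ exist in $L^2$, and
\begin{equation}\label{phin}
\phi_n=A_n\phi_{n+1},\qquad\|\phi_n\|_{L^2}\le\|u_0\|_{L^2},\qquad\|\phi_n-\ell(t_n)\|_{L^2}\le2\eps_n .
\end{equation}
Each $\phi_n$ has compact support. By the formula for the kernel of $e^{it\Delta}$, the free evolution of a compactly supported $L^2$ function is smooth for $t>0$. So the first identity in \eqref{phin} shows that $\phi_n\in C_c^\infty$ for all $n\ge1$.

\textbf{Step 2.} We treat large times. The Strichartz estimate and $W^{1,6}\subset L^\infty$ give $\|e^{it\Delta}\phi\|_{L^2(\R;L^\infty)}\le C\|\phi\|_{H^2}$. Let $A=1+\|\phi_1\|_{H^2}$ and let $\mu>0$ be small. We can then choose $t_0>1$ and $0<\delta_0\le\min\{1,\eps\}$ so that, with $\phi_0=e^{i(t_0-t_1)\Delta}\phi_1$,
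\[
\|e^{it\Delta}\phi\|_{L^2([0,\infty);L^\infty)}\le\mu\qquad\text{whenever }\|\phi-\phi_0\|_{H^2}\le\delta_0 .
\]
For such $\phi$, let $u$ be the $H^2$ solution with $u(t_0)=\phi$. On any interval $[t_0,t]$ of existence, its Duhamel term is bounded in $L^\infty H^2\cap L^2L^\infty$ by
\[
C\|F(u)\|_{L^1H^2}\le C\|u\|_{L^2L^\infty}^2\|u\|_{L^\infty H^2} .
\]
If $\mu$ is small in terms of $A$ and $\eps$, a continuity argument gives $\|u\|_{L^2L^\infty}\le2\mu$, $\|u\|_{L^\infty H^2}\le2A$ and $\|F(u)\|_{L^1H^2}\le\eps$ on $[t_0,\infty)$. Thus $u$ is global and scatters in $H^2$, and
\begin{equation}\label{late}
\|u(t)-\ell(t)\|_{L^2}\le\eps+\delta_0+2\eps_1\le3\eps\qquad\text{for }t\ge t_0 .
\end{equation}
We set $\rho_0=\infty$ and define $A_0$ as in Step 1, so that $\phi_0=A_0\phi_1$.

\textbf{Step 3.} We choose radii $\delta_n>0$ by induction. Write $\mathcal B_n=\{\phi:\|\phi-\phi_n\|_{H^2}\le\delta_n\}$ and $I_n=[t_{n+1},t_n]$. Suppose that $\delta_n$ is given, where $n\ge0$. Apply Proposition \ref{prop2} on $I_n$ with $v_0=\phi_{n+1}$ and $\rho=\rho_n$, and then Proposition \ref{prop1} to the resulting subsolution. In both we take the accuracy $\frac12\min\{\delta_n,\eps_n\}$.

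We obtain $\delta_{n+1}>0$ and, for each $\phi\in\mathcal B_{n+1}$, a weak solution $u_{n,\phi}$ with finitely many sinks on $I_n$ and $u_{n,\phi}(t_{n+1})=\phi$. By \eqref{p1a}, \eqref{p2a} and $\phi_n=A_n\phi_{n+1}$, the formula $\Phi_n(\phi)=u_{n,\phi}(t_n)$ defines a continuous map
\[
\Phi_n:\mathcal B_{n+1}\to\mathcal B_n .
\]
By \eqref{phin}, the free wave issued from $\phi_{n+1}$ at time $t_{n+1}$ stays within $\eps_n$ of $\ell$ in $L^2$. So \eqref{p1a} and \eqref{p2b} give
\begin{equation}\label{close}
\sup_{t\in I_n}\|u_{n,\phi}(t)-\ell(t)\|_{L^2}\le4\eps_n .
\end{equation}
For $n\ge1$, estimates \eqref{p1b} and \eqref{p2c} give, with an absolute constant $C$,
\begin{equation}\label{cube}
\int_{I_n}\int_{B_n}|u_{n,\phi}|^3\le C\big(2^{-n/4}\|u_0\|_{L^2}^3+\eps_n\big).
\end{equation}
Before passing to the next index, we use continuity to decrease $\delta_{n+1}$ so that
\begin{equation}\label{diam}
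\operatorname{diam}_{H^2}\ \Phi_m\circ\dots\circ\Phi_n(\mathcal B_{n+1})\le2^{-n}\qquad\text{for }0\le m\le n .
\end{equation}

\textbf{Step 4.} For fixed $m$, the sets in \eqref{diam} decrease as $n$ grows. Hence
\[
\xi_m=\lim_{n\to\infty}\Phi_m\circ\dots\circ\Phi_n(\phi_{n+1})
\]
exists in $H^2$ and lies in $\mathcal B_m$. By continuity, $\xi_m=\Phi_m(\xi_{m+1})$. Define $u=u_{n,\xi_{n+1}}$ on $I_n$, and on $[t_0,\infty)$ let $u$ be the solution of Step 2 with $u(t_0)=\xi_0$. These pieces agree at their common endpoints. So $u$ is a weak solution on $(0,\infty)$ that satisfies (i) and (iii).

By \eqref{late} and \eqref{close}, $\|u(t)-\ell(t)\|_{L^2}\le4\eps$ for all $t>0$, and $u(t)\to u_0$ in $L^2$ as $t\to0$. For any $R>0$, summing \eqref{cube} over $n\ge R$ shows that $u\in L^3((0,t_0)\times B_R)$. We may therefore let the lower time in \eqref{weak} tend to $0$. Thus $u$ is a weak solution on $[0,\infty)$ with $u(0)=u_0$.
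\end{proof}

\section{Continuation after the blow-up time}\label{sec6}

For radial solutions we use the following consequence of the localized virial identity, due to Merle, Rapha\"el and Szeftel \cite[Theorem 1.1]{MRS} and stated here for the cubic equation in $\R^3$. If $u_0\in H^1$ is radial and $T^*<\infty$, then, for $t$ near $T^*$,
\begin{equation}\label{MRS}
\int_t^{T^*}(T^*-t')\|\nabla u(t')\|_{L^2}^2\,dt'\le C(u_0)(T^*-t)^{2/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
Condition \eqref{integrable} is necessary by Definition \ref{defweak}. Conversely, assume that it holds. By \eqref{weak}, $\int u(t)\varphi\,dx$ has a limit as $t\uparrow T^*$ for every $\varphi\in C_c^\infty$. Since the mass is conserved, $u(t)$ converges weakly in $L^2$ to some $u^*$ with $M[u^*]\le M[u_0]$. Setting $u(T^*)=u^*$ gives a weak solution on $[0,T^*]$. We continue it by the solution of Theorem \ref{thm1} with datum $u^*$ at time $T^*$. This extension has all the stated properties.

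Next, H\"older's inequality and the conservation laws give, for $t<T^*$,
\[
\|u(t)\|_{L^3}^3\le\|u(t)\|_{L^2}\|u(t)\|_{L^4}^2=\|u_0\|_{L^2}\big(2\|\nabla u(t)\|_{L^2}^2-4E[u_0]\big)^{1/2}.
\]
So \eqref{integrable} holds if $\|\nabla u\|_{L^2}$ is integrable on $(0,T^*)$.

Finally, let $u_0$ be radial and $D_k=[T^*-2^{-k},T^*-2^{-k-1}]$. For large $k$, the Cauchy--Schwarz inequality and \eqref{MRS} yield
\[
\int_{D_k}\|\nabla u\|_{L^2}\,dt\le\Big(\int_{D_k}\frac{dt}{T^*-t}\Big)^{1/2}\Big(\int_{D_k}(T^*-t)\|\nabla u\|_{L^2}^2\,dt\Big)^{1/2}\le C\,2^{-k/3}.
\]
The right-hand side is summable in $k$, so every radial solution satisfies \eqref{integrable}.
\end{proof}

\end{document}
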